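\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fw}{\mathfrak w}
\newcommand{\rl}{\mathsf Q}
\newcommand{\Vk}{\mathsf V^k(\fg)}
\newcommand{\Lk}{\mathsf L_k(\fg)}
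\newcommand{\Wk}{\mathsf W^k(\fg,f)}
\newcommand{\catC}{\mathscr C_\Lambda}
\newcommand{\catR}{\mathscr R_\Lambda}
\newcommand{\catW}{\mathscr W_\Lambda}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\bU}{\mathbb U}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Loc}{Loc}

\begin{document}

\title[Relaxed highest-weight modules and W-algebras]
{Relaxed highest-weight modules and W-algebras:\\ an equivalence of categories and character formulae}
\author{Claude}
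\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the character of every simple relaxed highest-weight module over an affine
vertex algebra as the character of a simple W-algebra module divided by an explicit
product. The simple Lie algebra, the level and the top space are arbitrary.
Kawasetsu proved such a formula for cuspidal top spaces in type $A$ at non-critical level.
Our formula comes from an equivalence of abelian categories, given by a Ramond twisted
BRST reduction. The equivalence descends to all graded quotients of the affine vertex
algebra, including the simple one.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{relaxed highest-weight module} over an affine Lie algebra is generated by a weight
vector which is killed by the modes of positive loop degree, with no condition on the zero modes.
Such modules serve as standard modules in logarithmic conformal field theory, and their
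characters are the input of the standard Verlinde formula \cite{CR}.

For $\mathfrak{sl}_2$, the characters were proposed in \cite{CR} and established in \cite{KR1}.
Adamovi\'c \cite{Ad} explained their shape by building the modules from Virasoro modules,
a construction now called inverse reduction.

In higher rank, the simple modules are classified in \cite{KR2}.
Kawasetsu \cite{K} computed their characters when the type is $A_\ell$, the level is
non-critical and the top space is cuspidal: the string function is the character of a simple
module over the minimal W-algebra, divided by $\eta^{2\ell}$.
The proof compares two Kazhdan--Lusztig expansions, and the extension to general relaxed
modules is left there as a problem.
Inverse reduction has since been applied to $\mathfrak{sl}_3$ \cite{ACG,FRR}, and the
underlying embeddings of vertex algebras are known for hook-type W-algebras \cite{Feh}.
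Fasquel, Fursman and Ridout \cite{FFR} compute the reduction of the modules so obtained
for $\mathfrak{sl}_2$. They leave higher rank, and the exactness of reduction, open.

This paper treats all types, all levels and all top spaces, and it compares the modules
themselves as well as their characters.

We now describe the results. Let $\fg$ be a simple Lie algebra and $k\in\CC$.
By a theorem of Fernando, the top space of a simple relaxed highest-weight module $R$ over
$\Vk$ is the simple quotient of a module induced from a cuspidal $\fl$-module.
Here $\fp=\fl\oplus\fu$ is a parabolic subalgebra, and the simple ideals of $\fl$ have type $A$ or $C$.
We say that $R$ has \emph{type $\fp$}.
Let $\fz$ be the centre of $\fl$ and $r$ the rank of $[\fl,\fl]$.
Let $f$ be a sum of minimal nilpotent elements, one in each simple ideal of $\fl$.

For a weight $\Lambda$ of level $k$ we consider three categories, defined in
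Sections~\ref{sec:setting} and~\ref{sec:W}.
\begin{itemize}
\item $\catC$ consists of the modules which are semisimple over the Cartan subalgebra and whose
weights are bounded by $\Lambda$ in the directions transverse to $\fl$.
\item $\catR\subset\catC$ consists of those on which $r$ fixed commuting root vectors of $\fl$
act bijectively.
\item $\catW$ consists of the graded Ramond twisted $\Wk$-modules with the corresponding bound.
\end{itemize}
A version of BRST reduction gives a functor $H\colon\catC\to\catW$.
We write $H_f$ for the usual reduction, so that $\Wk=H_f(\Vk)$.

The weight multiplicities of an object $R$ of $\catR$ depend only on the energy and the $\fz$-weight.
When they are finite, they are recorded by a \emph{string function} $s[R](q,z)$, which
determines the full character. Put
\begin{equation}\label{eq:Theta}
\Theta(q,z)=\prod_{n\ge1}\Bigl((1-q^n)^{2r}\prod_{\sigma}
\bigl((1-q^{n-1}z^{-\sigma})(1-q^nz^{\sigma})\bigr)^{m_\sigma}\Bigr),
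\qquad m_\sigma=\dim[f,\fu^\sigma],
\end{equation}
where $\fu=\bigoplus_\sigma\fu^\sigma$ is the decomposition into $\fz$-weight spaces.

\begin{theorem}\label{thm:main}
Let $\fg$ and $\fp$ be as above and let $k$ be any complex number.
\begin{enumerate}
\item[(a)] The functor $H$ is exact on $\catC$ and sends each simple module to a simple module
or to zero. It restricts to an equivalence $\catR\simeq\catW$.
\item[(b)] Let $\cI$ be a graded ideal of $\Vk$. An object $M$ of $\catR$ is a module over
$\Vk/\cI$ if and only if $H(M)$ is a module over $H_f(\Vk/\cI)$.
\item[(c)] Every simple relaxed highest-weight module $R$ of type $\fp$ lies in some $\catR$.
The module $H(R)$ is simple, its weight spaces are finite-dimensional, and
\[
s[R](q,z)=\frac{\ch[H(R)](q,z)}{\Theta(q,z)}.
\]
Moreover, $R$ is determined by $H(R)$ and the coset of $\Lambda$ modulo the affine root lattice.
Every simple object of $\catW$ with finite-dimensional weight spaces arises in this way, once the
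restriction of $\Lambda$ to $[\fl,\fl]$ is moved off a countable union of hypersurfaces.
\end{enumerate}
\end{theorem}

For $\fl=\fg$ of rank $\ell$ we have $\Theta=\prod_n(1-q^n)^{2\ell}$. In type $A_\ell$ at
non-critical level, (c) then gives the character formula of \cite{K}; see
Section~\ref{sec:loc} and \eqref{eq:eta}.
Theorem~\ref{thm:main} covers in addition type $C_\ell$, the critical level, and the
parabolically induced top spaces in every type.
Parts (a) and (b) also identify submodule lattices and extensions.
We have not found them in the literature in rank greater than one.

It is noted in \cite{K} that, for $\ell>1$, the usual ``$-$'' reduction kills the modules with
cuspidal top space. We avoid this by letting the neutral ghost zero modes act on a Whittaker
module with generic character.
As in Arakawa's work on highest-weight modules \cite{A05,A11}, we first reduce induced and
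coinduced modules and then use resolutions.
Those papers assume that $f$ is minimal, or that it has a good even grading; neither is assumed here.
The argument works because the Kazhdan degrees on $\fl$ are non-negative, so that all our
spectral sequences converge.
The statement for top layers (Lemma~\ref{lem:top}) is essentially due to G.~Liu with Y.~Li and
M.~Li \cite{LL1,LL2}.
Equivalences of a similar shape, with Whittaker modules in place of weight modules, were proved
by Losev \cite{Lo} for finite W-algebras, and by Raskin \cite{Ra} and Dhillon and Raskin
\cite{DR} for principal affine W-algebras.

Part (b) allows modular properties to be transported. Let $\OO$ be the adjoint orbit of $f$,
let $\Lk$ be the simple quotient of $\Vk$, and let $c$ be its central charge.

\begin{theorem}\label{thm:modular}
Let $k$ be admissible. Suppose that $\Lk$ has associated variety $\overline\OO$ and that
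$H_f(\Lk)$ is simple. Let $R$ run over the simple relaxed highest-weight $\Lk$-modules of type
$\fp$, graded by $L_0$. Then the series
\[
q^{(\dim\OO-c)/24}\,\bigl(\Theta\cdot s[R]\bigr)(q,1),\qquad q=e^{2\pi\sqrt{-1}\tau},
\]
converge on the upper half-plane and span a finite-dimensional $SL_2(\ZZ)$-invariant space.
\end{theorem}

The simplicity of $H_f(\Lk)$ is conjectured in general \cite{KRW} and is known for minimal
$f$ \cite{A05}. So both hypotheses hold for cuspidal top spaces in types $A_2$ and $C_\ell$ at
admissible levels with denominator $2$. The case $A_2$ is \cite[Theorem 2]{K}.

Sections~\ref{sec:va} and~\ref{sec:setting} fix notation.
Section~\ref{sec:cusp} deals with cuspidal modules and Section~\ref{sec:relaxed} with their
affine inductions. The functor $H$ is constructed in Section~\ref{sec:W}.
Parts (a) and (c) of Theorem~\ref{thm:main} are proved in Section~\ref{sec:equiv}, and
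Theorem~\ref{thm:modular} in Section~\ref{sec:mod}.
The appendix contains the computations with filtrations, including the proof of part (b).

\section{Vertex algebras}\label{sec:va}

Let $V$ be a vertex superalgebra graded by conformal weights $\Delta\in\frac12\ZZ$.
A \emph{Ramond twisted module} is a module twisted by the automorphism $(-1)^{2\Delta}$.
Its fields have the form $a(z)=\sum_{n\in\ZZ}a_nz^{-n-\Delta_a}$.
The twisted Borcherds identity (see \cite[\S2]{A11}) gives
\begin{gather}
[a_m,b_n]=\sum_{i\ge0}\binom{m+\Delta_a-1}{i}(a_{(i)}b)_{m+n},\qquad
(\partial a)_n=-(n+\Delta_a)a_n,\label{eq:comm}\\
(a_{(-1)}b)_n=\sum_{m<0}a_mb_{n-m}\pm\sum_{m\ge0}b_{n-m}a_m
-\sum_{i\ge0}\binom{\Delta_a-1}{i+1}(a_{(i)}b)_n .\label{eq:nop}
\end{gather}
Note that $a_{(i)}b$ has conformal weight $\Delta_a+\Delta_b-i-1$. All brackets are superbrackets.

\section{Setting}\label{sec:setting}

\subsection{Graded Lie algebras}
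Fix a Cartan subalgebra $\fh\subset\fl$ and the normalised invariant form $(\cdot|\cdot)$ of $\fg$.
Put $\fs=[\fl,\fl]$ and let $\rl_\fl$ be its root lattice.
In each simple ideal of $\fs$ take the following roots, in the usual coordinates:
\begin{align*}
A_n&:\quad \epsilon_1-\epsilon_j\ \ (2\le j\le n+1),&&\text{including }\theta=\epsilon_1-\epsilon_{n+1},\\
C_n&:\quad \epsilon_1+\epsilon_j\ \ (1\le j\le n),&&\text{including }\theta=2\epsilon_1 .
\end{align*}
Together they form a basis $B$ of $\rl_\fl$. The root vectors $e_\beta$ ($\beta\in B$) span an abelian
subalgebra $\fm$. Let $S\subset U(\fm)$ be the multiplicative set that they generate.
Since each $\ad e_\beta$ is locally nilpotent, $S$ is an Ore set in all the enveloping algebras
below \cite{M}.

Let $f=\sum_\theta e_{-\theta}$ and $\chi=(f|\cdot)$, normalised by $\chi(e_\theta)=1$.
Let $x=\frac12\sum_\theta\theta^\vee$, and complete $2x,f$ to an $\mathfrak{sl}_2$-triple by
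$e\in\sum_\theta\CC e_\theta$. Write $\fg=\bigoplus_{j\in\frac12\ZZ}\fg_j$ for the eigenspaces
of $\ad x$, and put $\fn=\fg_{>0}$ and $\fn_0=\fn\cap\fl$. Then
\begin{equation}\label{eq:short}
\fl=\bigoplus_{|j|\le1}\fl_j,\qquad \fl_1=\bigoplus_\theta\CC e_\theta,\qquad \dim[f,\fl]=2r .
\end{equation}
Moreover, $\fm$ is the sum of $\fl_1$ and a Lagrangian subspace of $\fl_{1/2}$ for the form $\chi([a,b])$.

\subsection{Affine Kac--Moody algebras}
Let $\hat\fg=\fg[t,t^{-1}]\oplus\CC K\oplus\CC D$, with Cartan subalgebra $\hat\fh$ and root
lattice $\hat\rl$. We write $a_n=at^n$. There is a decomposition
\[
\hat\fg=\hat\fu_-\oplus\hat\fl\oplus\hat\fu_+,\qquad
\hat\fl=\fl\oplus\CC K\oplus\CC D,\qquad \hat\fu_+=\fu\oplus t\fg[t],
\]
with $\hat\fu_-$ opposite to $\hat\fu_+$. Put $\hat\fp_\pm=\hat\fl\oplus\hat\fu_\pm$ and
$\ft=\fz\oplus\CC D$. Restriction to $\ft$ embeds $\hat\rl/\rl_\fl$ in $\ft^*$.
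The $\ft$-weights of $\hat\fu_+$ generate a free commutative monoid $\Gamma$, whose basis comes
from the simple roots outside $\fl$. So the elements of $\Gamma$ have a height.

\begin{definition}
Let $\Lambda\in\hat\fh^*$ have level $k$. The category $\catC$ consists of the
$\hat\fh$-semisimple $\hat\fg$-modules whose weights lie in $\Lambda+\hat\rl$ and whose
$\ft$-weights lie in $\Lambda|_\ft-\Gamma$. The full subcategory $\catR$ consists of the
modules on which $S$ acts bijectively.
\end{definition}

Weight spaces may be infinite-dimensional here. The objects of $\catC$ are smooth, so they are
$\Vk$-modules. The subcategory $\catR$ is closed under kernels, cokernels and direct sums.

Write $M_\gamma$ for the $\ft$-weight spaces of $M$. The \emph{depth} of $\gamma$ is the height of
$\Lambda|_\ft-\gamma$, and $M_{[n]}$ is the sum of the $M_\gamma$ of depth $n$.
A \emph{layer} of weight $\gamma$ is an $\hat\fh$-semisimple $\hat\fl$-module whose weights lie
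in $\Lambda+\hat\rl$ and restrict to $\gamma$. These weights lie in a single coset of $\rl_\fl$.

\subsection{Induced and coinduced modules}\label{sec:ind}
For a graded $\hat\fp_+$-module (respectively $\hat\fp_-$-module) $M$ with weights as above, put
\[
\mathsf P(M)=U(\hat\fg)\otimes_{U(\hat\fp_+)}M,\qquad
\mathsf I(M)=\Hom_{U(\hat\fp_-)}(U(\hat\fg),M),
\]
where $\Hom$ is the span of the $\ft$-homogeneous maps.
For a layer $N$, with $\hat\fu_\pm$ acting trivially, write $\cV(N)=\mathsf P(N)$ and
$\cV^\vee(N)=\mathsf I(N)$.

Filtering $M$ by depth gives filtrations of $\mathsf P(M)$ and $\mathsf I(M)$ with factors
$\cV(M_\gamma)$ and $\cV^\vee(M_\gamma)$. Only finitely many factors contribute to a given depth.
For $M\in\catC$ there are natural maps
$\mathsf P(M)\twoheadrightarrow M\hookrightarrow\mathsf I(M)$.

Each layer of $\mathsf P(M)$ or $\mathsf I(M)$ is a sum of tensor products of layers of $M$ with
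finite-dimensional $\fl$-modules. An invertible operator plus a commuting nilpotent one is invertible.
So if $S$ acts bijectively on $M$, then $\mathsf P(M)$ and $\mathsf I(M)$ lie in $\catR$.

\section{Cuspidal modules}\label{sec:cusp}

A weight module with finite multiplicities is \emph{cuspidal} if all root vectors act bijectively.

\begin{theorem}[\cite{Fer}]\label{thm:fer}
A simple weight module with finite multiplicities over a reductive Lie algebra is the simple
quotient of a module parabolically induced from a simple cuspidal module over a Levi subalgebra.
The simple ideals of this Levi subalgebra have type $A$ or $C$.
\end{theorem}

Let $\psi$ be the character of $\fm$ with $\psi(e_\beta)=1$ for all $\beta\in B$.
For an $\fs$-module $N$, put
\[
\bar H(N)=H_0(\fm,N\otimes\CC_\psi)=N\big/{\textstyle\sum_\beta}(e_\beta+1)N .
\]
Then $\bar H(N)=\mathsf G\otimes_{U(\fs)}N$ for the right module $\mathsf G=\bar H(U(\fs))$.
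Hence the algebra $Z=\End_{U(\fs)}(\mathsf G)$ acts on $\bar H(N)$.
It is the finite W-algebra of $(\fs,f)$.

\begin{lemma}[cf.\ \cite{LL1,LL2}]\label{lem:top}
Let $\mu\in(\fh\cap\fs)^*$. Consider the $(\fh\cap\fs)$-semisimple $\fs$-modules $N$ with weights in
$\mu+\rl_\fl$.
\begin{enumerate}
\item[(i)] We have $H_i(\fm,N\otimes\CC_\psi)=0$ for $i>0$. The space $\bar H(N)$ is isomorphic to
every weight space of $S^{-1}N$.
\item[(ii)] $\bar H$ is an equivalence from those $N$ on which $S$ acts bijectively to all $Z$-modules.
\item[(iii)] Let $E$ be a finite-dimensional simple $Z$-module. For $\mu$ outside a countable union
of hypersurfaces, the module corresponding to $E$ in \textup{(ii)} is simple and cuspidal.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The homology is $\mathrm{Tor}^{U(\fm)}$ against the point $e_\beta=-1$, so it does not change
when $S$ is inverted. As $B$ is a basis of $\rl_\fl$, the module $S^{-1}N$ is freely generated over
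$\CC[e_\beta^{\pm1}]$ by any one weight space.

(ii) Let $h_\beta\in\fh\cap\fs$ be the basis dual to $B$. The algebra $S^{-1}U(\fs)$ is free over
$\CC[e_\beta^{\pm1}]$ on its weight zero part $A$, in which the $h_\beta$ are central.
Conjugation by $e_\beta$ is a locally unipotent automorphism $\tau_\beta$. These automorphisms commute,
and $\tau_\beta(h_{\beta'})=h_{\beta'}-\delta_{\beta\beta'}$.
So the $\log\tau_\beta$ are commuting locally nilpotent derivations of $A$ with slices $-h_\beta$.
It follows that $A=Z'\otimes\CC[h_\beta]$, where $Z'$ is the algebra of invariants. Thus
\[
S^{-1}U(\fs)=Z'\otimes\mathcal D,
\]
where $\mathcal D=\CC\langle e_\beta^{\pm1},h_\beta\rangle$ is the algebra of differential
operators on a torus. The modules in question are therefore the
$E\otimes e^\mu\CC[e_\beta^{\pm1}]$, with $E$ any $Z'$-module, and $\bar H$ recovers $E$.

It remains to identify $Z'$ with $Z$. Each $e_\beta+1$ acts locally nilpotently on $\mathsf G$, so $S$
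acts bijectively on it. Hence $\mathsf G=Z'\otimes\bigl(\mathcal D/\sum_\beta(e_\beta+1)\mathcal D\bigr)$.
The second factor is a simple right $\mathcal D$-module with only scalar endomorphisms. So $Z=Z'$.

(iii) The element $e_{-\beta}e_\beta\in Z\otimes\CC[h_{\beta'}]$ acts on the $\mu$-weight space $E$
with a determinant $p_\beta(\mu)$ which is polynomial in $\mu$.
The Casimir element of the $\mathfrak{sl}_2$ of $\beta$ commutes with $e_\beta$, so it has the same
eigenvalues on all the weight spaces $\mu+n\beta$. Hence $p_\beta(\mu+n\beta)\ne0$ for large $n$,
and $p_\beta\neq0$.

Suppose that no $p_\beta$ has a zero in $\mu+\rl_\fl$. Then all $e_{\pm\beta}$ are injective.
So every submodule has constant multiplicities, and $S$ acts bijectively on it.
By (ii) the module is simple. Its support is a whole coset, so it is cuspidal by Theorem~\ref{thm:fer}.
\end{proof}

\section{Relaxed highest-weight modules}\label{sec:relaxed}

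As in \cite{K}, a relaxed highest-weight module is an $\hat\fh$-semisimple $\hat\fg$-module of level
$k$ with finite multiplicities, generated by a weight vector that $t\fg[t]$ kills.
If it is simple, then so is its top space. By Theorem~\ref{thm:fer}, the simple ones are exactly the simple
quotients $\cL(N)$ of the modules $\cV(N)$, where $\fp$ varies and $N$ is a simple cuspidal layer.
These are the modules of type $\fp$.

\begin{lemma}\label{lem:LN}
If $N$ is a simple cuspidal layer, then $\cL(N)$ lies in $\catR$.
\end{lemma}

\begin{proof}
Each $e_\beta$ is surjective on $\cV(N)$, hence on $\cL(N)$.
The vectors killed by a power of $e_\beta$ form a submodule of $\cL(N)$ which does not contain $N$.
This submodule is zero.
\end{proof}

Let $M\in\catR$ have finite multiplicities. All weight spaces in a layer $M_\gamma$ have the same
dimension $d_\gamma$. Writing $e^\gamma=q^{-\gamma(D)}z^{\gamma|_\fz}$, we define
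\[
s[M](q,z)=\sum_\gamma d_\gamma e^\gamma .
\]
The full character of $M$ is $\sum_{\nu\in\Lambda+\hat\rl}d_{\nu|_\ft}e^\nu$.

\section{W-algebras}\label{sec:W}

\subsection{Affine W-algebras}
We recall the construction of \cite{KRW,KW}. In the sums below, $a$ and $b$ run over a basis of root
vectors of $\fn$. Let $C=\Vk\otimes\mathcal F$, where $\mathcal F$ is generated by dual odd fields
$\varphi_a,\varphi^a$ and by even fields $\Phi_a$ ($a\in\fg_{1/2}$). We set $\Phi_a=0$ for
$a\in\fg_{\ge1}$.

For $a\in\fg_j$, the fields $a$ and $\varphi_a$ have conformal weight $1-j$, the field $\varphi^a$ has
weight $j$, and $\Phi_a$ has weight $\frac12$. The ghost number is $-1$ on $\varphi_a$ and $1$ on $\varphi^a$.
The differential $d$ is the zero mode of
\[
\sum_a\bigl(a+\Phi_a+\chi(a)\bigr)\varphi^a-\frac12\sum_{a,b}\varphi_{[a,b]}\varphi^a\varphi^b .
\]
One sets $H_f(V)=H^0(V\otimes\mathcal F,d)$ and $\Wk=H_f(\Vk)$.

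For $v\in\fg$, let $J_v=v+\sum_a{:}\varphi_{[v,a]}\varphi^a{:}$, where $[v,a]$ is projected to $\fn$.
Let $C^-$ be the vertex subalgebra generated by the $J_v$ ($v\in\fg_{\le0}$), the $\Phi_a$ and the
$\varphi^a$. These generators have positive conformal weight.
We use the following facts, valid for every $k$ \cite[Theorems 2.1 and 4.1]{KW}.
\begin{itemize}
\item $C^-$ is a subcomplex, freely generated by the fields just listed, and $\Wk$ is its algebra of
cocycles of ghost number $0$.
\item $\Wk$ is strongly generated by elements $w_v$ of weight $1+j$, for $v\in\fg^f\cap\fg_{-j}$.
The difference $w_v-J_v$ is a combination of normally ordered monomials in the generators of $C^-$,
each having at least two factors or containing a derivative.
\item For $h\in\fz$, the element $w_h-J_h$ is quadratic in the $\Phi_a$, and $(w_h)_{(0)}$ is the
natural action of $h$ on $C$.
\end{itemize}
We let $v$ run over a basis of $\fg^f$ which is homogeneous for $x$ and $\fz$ and contains bases
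of $\fz$ and $\fs^f$. We take $w_v$ of the same $\fz$-weight as $v$.

\subsection{The reduction functor}\label{sec:functor}
Let $U$ be the superalgebra generated by the modes $a_n$ ($a\in\fg$), $\varphi_{a,n}$, $\varphi^a_n$ and
$\Phi_{a,n}$, for $n\in\ZZ$. The $a_n$ satisfy the affine relations at level $k$.
The other non-zero brackets are
\[
[\varphi_{a,m},\varphi^b_n]=\delta_{ab}\delta_{m+n,0},\qquad
[\Phi_{a,m},\Phi_{b,n}]=\chi([a,b])\delta_{m+n,0}.
\]
The span of the modes decomposes as $\fa_-\oplus\fa_0\oplus\fa_+$, according as the $\ft$-weight lies in
$-\Gamma\setminus\{0\}$, is zero, or lies in $\Gamma\setminus\{0\}$.
The modes in $\fa_0$ are those with $n=0$ and $a\in\fl$. Correspondingly $U=U_-\otimes U_0\otimes U_+$.

Let $\cA=U(\fn_0)\otimes_{U(\fm)}\CC_\psi$. Since $\fl_1$ acts on it by $\chi$, it is a module over the
Weyl algebra of the $\Phi_{a,0}$ ($a\in\fl_{1/2}$), and it is simple.
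Let $F_0=\cA\otimes\bigwedge\fn_0$, where $\varphi_{a,0}$ acts by multiplication and $\varphi^a_0$ by
contraction. Give $F_0$ the $\ft$-weight $0$.
Let $F$ be the module over all modes of $\mathcal F$ induced from $F_0$, with those in $\fa_+$ acting by zero.
The modes of $\mathcal F$ in $\fa_+$ and in $\fa_-$ are dual to each other. So $F$ is simple, and it is also
coinduced from $F_0$.

For $M\in\catC$, the space $C(M)=M\otimes F$ is a Ramond twisted $C$-module (cf.\ \cite{KW08,A11}).
The field of $a\in\fg_j$ is $\sum_na_nz^{-n-1+j}+k(x|a)z^{-1}$, and the other generating fields are as in
Section~\ref{sec:va}. The differential acts as
\begin{equation}\label{eq:d}
d=\sum_{a,n}(a_n+\Phi_{a,n})\varphi^a_{-n}+\sum_a\chi(a)\varphi^a_0
-\frac12\sum_{a,b,m,n}\varphi_{[a,b],m+n}\varphi^a_{-m}\varphi^b_{-n}.
\end{equation}
Let $H^i(M)$ be its cohomology, and put $H(M)=H^0(M)$. These are $\ft$-graded Ramond twisted $\Wk$-modules.

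For $h\in\fz$, the difference between $w_{h,0}$ and the action of $h$ on $C(M)$ acts only on $F$ and
commutes with the modes of $\mathcal F$. By Schur's lemma it is a scalar $\varrho(h)$, independent of $M$.

\begin{definition}
The category $\catW$ consists of the Ramond twisted $\Wk$-modules
$E=\bigoplus_{\gamma\in\Lambda|_\ft-\Gamma}E_\gamma$ such that $w_{v,n}$ has the $\ft$-weight of $v_n$,
and $w_{h,0}$ acts on $E_\gamma$ by $\gamma(h)+\varrho(h)$ for $h\in\fz$.
Morphisms and submodules are graded. We put $\ch[E](q,z)=\sum_\gamma\dim E_\gamma\,e^\gamma$.
\end{definition}

Thus $H$ is a functor $\catC\to\catW$. It commutes with direct sums.

Let $w_-^\ba$ and $w_+^\bc$ denote the ordered monomials in the modes $w_{v,n}$ of negative and of positive
$\ft$-weight, respectively. Let $w_0^\bb$ denote the ordered monomials in the $w_{v,0}$ with $v\in\fs^f$.

\begin{lemma}\label{lem:pbw}
Fix $\gamma$. Any product of modes of $\Wk$ acts on $E_\gamma$ as a finite linear combination of the
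monomials $w_-^\ba w_0^\bb w_+^\bc$, with coefficients independent of $E\in\catW$.
\end{lemma}

\begin{proof}
Use induction on the sum of the conformal weights of the factors. By \eqref{eq:comm} and \eqref{eq:nop},
we may expand in modes of generators and reorder them, at the cost of terms with a smaller sum.
The depth of $\gamma$ truncates the infinite sums, independently of $E$.
The $w_{h,0}$ with $h\in\fz$ act on each weight space by known scalars.
\end{proof}

\subsection{Reduction of induced and coinduced modules}
Suppose that $\gamma$ has the least depth among the weights of $M$, and let $N=M_\gamma$.
Then $C(M)_\gamma$ is the complex $X(N)=N\otimes F_0$. Its differential $d_0\in U_0$ is the sum of the
terms of \eqref{eq:d} with all factors in $\fa_0$.
This is the Chevalley--Eilenberg complex for $H_\bullet(\fn_0,N\otimes\cA)$, which equals
$H_\bullet(\fm,N\otimes\CC_\psi)$ by Shapiro's lemma. So Lemma~\ref{lem:top}(i) gives
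\begin{equation}\label{eq:top}
H^0(X(N))=\bar H(N),\qquad H^i(X(N))=0\quad(i\ne0).
\end{equation}
The next two statements are proved in Appendices~\ref{app:std} and~\ref{app:zero}.

\begin{proposition}\label{prop:std}
Let $N$ be a layer of weight $\gamma$. Then $H^i(\cV(N))=H^i(\cV^\vee(N))=0$ for $i\ne0$, and the maps
\begin{align*}
\bigoplus_\ba\bar H(N)&\to H(\cV(N)),&(u_\ba)&\mapsto\sum_\ba w_-^\ba u_\ba,\\
H(\cV^\vee(N))&\to\bigoplus_\bc\bar H(N),&u&\mapsto\bigl((w_+^\bc u)_\gamma\bigr)_\bc
\end{align*}
are bijective. Here $(\cdot)_\gamma$ is the component of weight $\gamma$.
\end{proposition}

In particular, $H(\cV(N))$ is generated by $\bar H(N)$, and every non-zero submodule of $H(\cV^\vee(N))$
meets $\bar H(N)$.

\begin{lemma}\label{lem:zero}
For each $\gamma$ there are elements $\zeta_v\in Z$ $(v\in\fs^f)$ such that $w_{v,0}$ acts on
\eqref{eq:top} as $\zeta_v$. The ordered monomials in the $\zeta_v$ form a basis of $Z$.
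\end{lemma}

\section{The equivalence and the characters}\label{sec:equiv}

\subsection{Exactness}

\begin{proposition}\label{prop:exact}
For $M\in\catC$ we have $H^i(M)=0$ for $i\neq0$, so that $H$ is exact. Moreover,
$H(M)\cong H(S^{-1}M)$, and this vanishes only if $S^{-1}M=0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:std} and Section~\ref{sec:ind}, the vanishing holds for $\mathsf P(M)$ and
$\mathsf I(M)$. Hence
\[
H^i(M)\cong H^{i+1}\bigl(\ker(\mathsf P(M)\to M)\bigr)\quad(i>0),\qquad
H^i(M)\cong H^{i-1}(\mathsf I(M)/M)\quad(i<0).
\]
In a fixed depth, the ghost numbers occurring in $C(M)$ are bounded independently of $M$.
Iterating the two isomorphisms therefore proves the vanishing.

If $S^{-1}M=0$, then $H(\mathsf P(M))=0$ by Lemma~\ref{lem:top}(i) and Proposition~\ref{prop:std}.
So $H(M)=0$. For general $M$, this applies to the kernel and the cokernel of $M\to S^{-1}M$,
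and gives $H(M)\cong H(S^{-1}M)$.
Finally, if $S^{-1}M\neq0$, apply \eqref{eq:top} to one of its layers of least depth.
\end{proof}

\subsection{Submodules}

\begin{proposition}\label{prop:sub}
Let $M\in\catR$. Every submodule $E\subset H(M)$ equals $H(M')$ for a subobject $M'$ of $M$ in $\catR$.
\end{proposition}

\begin{proof}
Since $H$ is exact and commutes with direct sums, there is a largest subobject $M_1$ with
$H(M_1)\subset E$. Passing to $M/M_1$, we may assume that $M_1=0$. We must then show that $E=0$.
Suppose not, and let $\gamma$ be a weight of $E$ of least depth, say $n$.

The layers of depth at least $n$ form a $\hat\fp_-$-submodule $M_{[\ge n]}$.
Let $M_2\in\catR$ be the kernel of $M\to\mathsf I(M/M_{[\ge n]})$. It vanishes in depth less than $n$.
The target has a finite filtration whose factors are modules $\cV^\vee(N)$ with $N$ of depth less than $n$.
By Proposition~\ref{prop:std}, its reduction has no non-zero submodule concentrated in depth at least $n$.
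Hence $E\subset H(M_2)$.

By Lemma~\ref{lem:zero}, $E_\gamma$ is a $Z$-submodule of $\bar H((M_2)_\gamma)$.
By Lemma~\ref{lem:top}(ii), $E_\gamma=\bar H(N)$ for a non-zero $N\subset(M_2)_\gamma$ on which $S$ acts
bijectively. As $\hat\fu_+N=0$, there is a map $\cV(N)\to M_2$. Its image $M_3$ is a non-zero subobject.
The module $H(M_3)$ is a quotient of $H(\cV(N))$, so it is generated by $E_\gamma$ and lies in $E$.
This contradicts $M_1=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(a)}
On $\catR$, the functor $H$ is exact and kills no non-zero object. So it is faithful and it reflects
isomorphisms.

To see that it is full, let $\phi\colon H(M)\to H(M')$ be a morphism. By Proposition~\ref{prop:sub},
its graph is $H(M'')$ for some $M''\subset M\oplus M'$. The projection $M''\to M$ is an isomorphism,
because its reduction is. The resulting map $M\to M'$ reduces to $\phi$.

The essential image is closed under direct sums and, by Proposition~\ref{prop:sub}, under submodules and
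quotients. So it suffices to show that it contains each module generated by one vector $u'$ of some weight
$\gamma$. Call $\bc$ \emph{relevant} if $\gamma+\wt\bc\in\Lambda|_\ft-\Gamma$.
There are finitely many relevant $\bc$, and the other $w_+^\bc$ kill all vectors of weight $\gamma$.
We shall find $M\in\catR$ and $u\in H(M)_\gamma$ such that
\begin{equation}\label{eq:free}
\text{the vectors }w_-^\ba w_0^\bb w_+^\bc u,\text{ with $\bc$ relevant, are linearly independent.}
\end{equation}
Then Lemma~\ref{lem:pbw} shows that $u\mapsto u'$ extends to a surjection from the submodule generated by
$u$, as required.

For relevant $\bc$, let $N_\bc$ be the layer of weight $\gamma+\wt\bc$ that corresponds to the regular
$Z$-module in Lemma~\ref{lem:top}(ii). Put $M_\bc=\mathsf I(\cV(N_\bc))$.
This module contains $\cV(N_\bc)$ and maps onto $\cV^\vee(N_\bc)$, and all three have top layer $N_\bc$.
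By Propositions~\ref{prop:std} and~\ref{prop:exact}, there is $u_\bc\in H(M_\bc)_\gamma$ with
\[
w_+^{\bc'}u_\bc=\delta_{\bc\bc'}\cdot1\in Z=\bar H(N_\bc)\qquad\text{whenever }\wt\bc'=\wt\bc .
\]
If $\wt\bc'\neq\wt\bc$ and $\wt\bc'$ has at least the height of $\wt\bc$, then $w_+^{\bc'}u_\bc=0$ for
weight reasons.

Let $M=\bigoplus_\bc M_\bc$ and $u=(u_\bc)$. Suppose that there is a non-trivial linear relation, with
coefficients $\lambda_{\ba\bb\bc}$, among the vectors in \eqref{eq:free}. Choose a $\bc$ of least height
occurring in it. The component of the relation in $H(M_\bc)$ reads
\[
\sum_{\ba,\bb}\lambda_{\ba\bb\bc}\,w_-^\ba w_0^\bb\cdot1=0\quad\text{in }H(\cV(N_\bc))\subset H(M_\bc).
\]
This contradicts Proposition~\ref{prop:std} and Lemma~\ref{lem:zero}. So \eqref{eq:free} holds, and
$\catR\simeq\catW$.

Finally, let $L\in\catC$ be simple. Any non-zero subobject of $S^{-1}L$ in $\catR$ meets the image of $L$,
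so it contains that image and is all of $S^{-1}L$. Hence $H(L)\cong H(S^{-1}L)$ is simple or zero. \qed

\subsection{Proof of Theorem~\ref{thm:main}(c)}
We first prove that
\begin{equation}\label{eq:char}
\ch[H(M)]=\Theta\cdot s[M]
\end{equation}
for every $M\in\catR$ with finite multiplicities. Let $N$ be a layer of weight $\gamma$ and constant
multiplicity $m$. By the PBW theorem, Proposition~\ref{prop:std} and Lemma~\ref{lem:top}(i),
\[
s[\cV(N)]=m\,e^\gamma\ch\Sym(\hat\fu_-),\qquad
\ch[H(\cV(N))]=m\,e^\gamma\ch\Sym(\hat\fu_-^f).
\]
The quotient $\hat\fu_-/\hat\fu_-^f$ has the same $\ft$-weights as $[f,\hat\fu_-]$.
Dual $\mathfrak{sl}_2$-modules are isomorphic, so \eqref{eq:short} shows that
$\ch\Sym[f,\hat\fu_-]=\Theta^{-1}$. Thus \eqref{eq:char} holds for $\cV(N)$, and hence for $\mathsf P(M)$.

The kernel of $\mathsf P(M)\to M$ has finite multiplicities and a greater least depth than $M$.
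Both sides of \eqref{eq:char} are additive, so iterating proves \eqref{eq:char} in each depth.

Now let $R$ be a simple relaxed highest-weight module of type $\fp$, and take for $\Lambda$ a weight of its
cuspidal layer. Then $R\in\catR$ by Lemma~\ref{lem:LN}. By (a), $H(R)$ is simple and determines $R$ within
$\catR$. The character formula is \eqref{eq:char}.

Conversely, let $E$ be a simple object of $\catW$ with finite-dimensional weight spaces, and let $\gamma$ be
a weight of least depth. By Lemmas~\ref{lem:pbw} and~\ref{lem:zero}, $E_\gamma$ is a simple $Z$-module.
The category $\catW$ depends only on $\Lambda|_\ft$, so we may choose the restriction of $\Lambda$ to
$\fh\cap\fs$ freely. By (a), $E=H(R)$ for a simple object $R$ of $\catR$, and $N=R_\gamma$ satisfies
$\bar H(N)=E_\gamma$. Off the hypersurfaces of Lemma~\ref{lem:top}(iii), $N$ is simple and cuspidal.
Then $R$ is a quotient of $\cV(N)$, so it maps onto $\cL(N)\in\catR$. Hence $R=\cL(N)$. \qed

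\subsection{Twisted localisation}\label{sec:loc}
For $\nu\in\CC^B$, let $\Loc_\nu M$ be the twist of $S^{-1}M$ by the automorphism
$\exp(\sum_\beta\nu_\beta\log\tau_\beta)$ of $S^{-1}U(\hat\fg)$. This is Mathieu's twisted localisation \cite{M}.

\begin{proposition}\label{prop:loc}
Let $L\in\catC$ be simple. Then $H(\Loc_\nu L)\cong H(L)$. If $S^{-1}L$ has finite multiplicities, then
$s[\Loc_\nu L]=\ch[H(L)]/\Theta$.
\end{proposition}

\begin{proof}
The two reductions are both zero or both simple. The automorphism fixes $\ft$, $S$ and $Z=Z'$, so their top
layers are isomorphic $Z$-modules of the same weight. A simple object of $\catR$ is the unique simple
quotient in $\catR$ of $\cV(N)$, where $N$ is its top layer. So by (a) and Lemma~\ref{lem:top}(ii), a simple
object of $\catW$ is determined by its top layer. The second claim follows from \eqref{eq:char}.
\end{proof}

\begin{remark}
For $\fl=\fg=A_\ell$ and $L$ a highest-weight module, this is the form in which the formula is stated in
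\cite{K}, with an even good grading in place of the Dynkin grading.
Whenever $L$ is a highest-weight module at non-critical level, its character is known from \cite{KT}.
The multiplicities of $\Loc_\nu L$ are then the limits of those of $L$ along $\sum_{\beta\in B}\beta$.
\end{remark}

\section{Modular invariance of string functions}\label{sec:mod}

Let $k$ be non-critical, and suppose that $-D$ acts on $M$ as the Sugawara operator.
The conformal vector of $\Wk$ is the sum of the Sugawara vector, $\partial x$ and the conformal vector of
$\mathcal F$ \cite{KRW}. Let $c_W$ be its central charge.

We compute $L_0-c_W/24$ on $C(M)$ one tensor factor at a time.
On $M$, the twist and the term $\partial x$ together change $L_0$ by $-k(x|x)/2$ and $c$ by $-12k(x|x)$.
So this factor contributes $-D-c/24$.
On the states of $D$-degree zero, each pair $(\varphi_a,\varphi^a)$ contributes $1/12$, whatever its
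conformal weights, and each conjugate pair of fields $\Phi_a$ contributes $-1/12$.
Since $\dim\OO=2\dim\fn-\dim\fg_{1/2}$, we obtain
\begin{equation}\label{eq:norm}
L_0-c_W/24=-D+(\dim\OO-c)/24\qquad\text{on }H(M).
\end{equation}
If $\fl=\fg$ has type $A_\ell$ or $C_\ell$, then $\dim\OO=2\ell$, and Theorem~\ref{thm:main}(c) becomes
\begin{equation}\label{eq:eta}
q^{-c/24}s[R](q)=\frac{\tr_{H(R)}q^{L_0-c_W/24}}{\eta(q)^{2\ell}} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:modular}]
By hypothesis, $H_f(\Lk)$ is the simple W-algebra $\mathsf W_k(\fg,f)$. It is lisse \cite{A15}, so its simple
positive energy Ramond twisted modules are finite in number and have finite-dimensional $L_0$-eigenspaces.
By \cite[Main Theorem 1]{AvE}, their characters $\tr q^{L_0-c_W/24}$ converge on the upper half-plane and span
an $SL_2(\ZZ)$-invariant space.

Each such module lies in some $\catW$. Indeed, the $w_{h,0}$ ($h\in\fz$) act semisimply on it, and it is
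generated by a vector of its top space with maximal $\fz$-weight.
By Theorem~\ref{thm:main}(b) and (c), these modules are exactly the $H(R)$.
By \eqref{eq:char} and \eqref{eq:norm}, their characters are the series in the statement.
\end{proof}

\appendix
\section{Proofs}

\subsection{The Kazhdan filtration}\label{app:K}
Let $\cU$ be the algebra spanned by the $\ft$-homogeneous series $\sum u_-u_0u_+$ of PBW monomials of $U$
having finitely many terms for each weight of $u_+$.
It acts on every $\ft$-graded $U$-module of bounded-below depth, and these modules form a faithful family.
By \eqref{eq:nop}, the modes of all elements of $C$ lie in $\cU$. In $\cU$ we have $d^2=0$ and $[d,w_{v,n}]=0$.

Define the \emph{degree} of a generating mode to be the conformal weight of its field.
Let $\cU^{\le s}$ consist of the series whose monomials all have degree at most $s$. The defining relations give
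\[
\cU^{\le s}\,\cU^{\le s'}\subset\cU^{\le s+s'},\qquad
[\cU^{\le s},\cU^{\le s'}]\subset\cU^{\le s+s'-1},\qquad d\in\cU^{\le1}.
\]
Every mode of an element of $C$ of conformal weight $s$ lies in $\cU^{\le s}$.
Its symbol is found by deleting the monomials that contain derivatives and treating the fields as
supercommuting generating series. Both facts follow from \eqref{eq:comm} and \eqref{eq:nop}, by induction on
the number of factors.

Write $\varphi_\theta=\varphi_{e_\theta}$. The following consequence of \eqref{eq:short} is used throughout.
\begin{equation}\label{eq:pos}
\text{The modes in $\fa_0$ have degree $\ge0$, with equality only for $e_{\theta,0}$ and $\varphi_{\theta,0}$.}
\end{equation}

\subsection{Proof of Proposition~\ref{prop:std}}\label{app:std}
Let $\bU_-=U_-U_0$ be the quotient of $\cU$ by the left ideal of series in which every $u_+\neq1$.
Let $\bU_+=U_0U_+$ be the quotient by the right ideal of series in which every $u_-\ne1$.
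As $d$ has weight zero, $[d,\cdot]$ preserves both ideals.
It makes $\bU_-$ a right, and $\bU_+$ a left, differential graded (dg) module over $(U_0,[d_0,\cdot])$.
Since $F$ is both induced and coinduced, there are isomorphisms of complexes
\[
C(\cV(N))\cong\bU_-\otimes_{U_0}X(N),\qquad
C(\cV^\vee(N))\cong\Hom_{U_0}(\bU_+,X(N)).
\]
The monomials $w_-^\ba$ and $w_+^\bc$ are cocycles. So they define maps from free dg modules,
\[
\iota_-\colon\bigoplus_\ba w_-^\ba U_0\to\bU_-,\qquad
\iota_+\colon\bigoplus_\bc U_0w_+^\bc\to\bU_+ .
\]
By \eqref{eq:top}, it is enough to show that $\iota_\pm$ is a homotopy equivalence of dg $U_0$-modules in each
$\ft$-weight. We fix a weight and treat both signs together.

\emph{Step 1: a quasi-isomorphism suffices.}
In the fixed weight, $\bU_\pm$ has a finite $U_0$-basis of monomials $u\in U_\pm$.
Suppose that the basis element $u'$ occurs in $[d,u]$. By \eqref{eq:pos}, $\deg u'\le\deg u$.
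If equality holds, the coefficient of $u'$ is a polynomial in the $e_{\theta,0}$ and $\varphi_{\theta,0}$.
It then has ghost number at most $0$, so $u'$ has greater ghost number than $u$.
Thus the differential is strictly triangular, and the cone of $\iota_\pm$ is a finite iterated extension of
free dg modules. Such a module is contractible as soon as it is acyclic.

\emph{Step 2: symbols.}
Filter the source and the target by degree, giving $w_{v,n}$ the conformal weight of $w_v$.
By \eqref{eq:pos}, these filtrations are exhaustive and bounded below. So it suffices to prove that the map of
supercommutative dg algebras
\begin{equation}\label{eq:gr}
\gr\iota_\pm\colon\Sym(\fw_\pm\oplus\fa_0)\to\Sym(\fa_\pm\oplus\fa_0)
\end{equation}
is a quasi-isomorphism. Here $\fw_\pm$ is spanned by the modes $w_{v,n}$ whose weight has the given sign.
By \eqref{eq:d}, the differential $\bar d$ of the target is given by
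\begin{align*}
\bar d\varphi_{a,n}&=a_n+\Phi_{a,n}+\chi(a)\delta_{n,0}+\cdots,&
\bar d\,b_n&=\sum_{a,m}\varphi^a_{-m}[a,b]_{m+n}\quad(b\in\fg),\\
\bar d\Phi_{b,n}&=\sum_a\chi([a,b])\varphi^a_n,&
\bar d\varphi^a_n&=\cdots .
\end{align*}
The dots are quadratic in the odd variables, and the variables in $\fa_\mp$ are set to zero.

\emph{Step 3: the variables of degree and weight zero.}
Put $y_\theta=e_{\theta,0}+1$. Since $e_\theta$ is central in $\fn_0$, we have $\bar d\varphi_{\theta,0}=y_\theta$.
So the $y_\theta$ and $\varphi_{\theta,0}$ generate a Koszul complex $A^0$, with cohomology $\CC$.
Write either side of \eqref{eq:gr} as $A'\otimes A^0$, where $A'$ is generated by the other variables.

Filter by the ghost number of $A'$, which is bounded in each weight.
As $A^0$ lies in non-positive ghost numbers, $\bar d$ strictly raises this filtration on $A'$.
So the associated graded differential is that of $A^0$ alone. It follows that setting
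$y_\theta=\varphi_{\theta,0}=0$ is a quasi-isomorphism $A'\otimes A^0\to A'$.
We make this substitution on both sides of \eqref{eq:gr}.

\emph{Step 4: linear parts.}
Now both algebras are finite-dimensional in each weight and degree, and $\bar d$ has no constant terms.
Filter them by the powers of the ideals generated by the variables. The associated graded complexes are the
symmetric algebras of the linear parts. By the K\"unneth formula, it remains to compare these linear parts.

In weight zero they coincide. For a non-zero weight, let $T\subset\hat\fu_\pm$ be the corresponding $\ft$-weight
space. It is a finite-dimensional $\mathfrak{sl}_2$-module. The invariant form identifies the span of the
$\varphi^a_n$ of this weight with $T_{<0}$. So the linear part of the target is a complex
\[
T_{>0}\longrightarrow T\oplus T_{1/2}\longrightarrow T_{<0}
\]
in ghost numbers $-1,0,1$, spanned by the $\varphi_{a,n}$, the $b_n$ and $\Phi_{b,n}$, and the $\varphi^a_n$.
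Divide it by the acyclic subcomplex spanned by the $\varphi_{a,n}$ and their differentials.
The result is, up to signs, $\ad f\colon T_{\le1/2}\to T_{<0}$. This map is surjective with kernel $T^f$.

On the other hand, the generators of $C^-$ involve no current $e_\theta$. So the description of $w_v$ in
Section~\ref{sec:W} shows that the symbol of $w_{v,n}$ has linear part $v_n$. These elements form a basis of $T^f$.
Hence the linear part of \eqref{eq:gr} is a quasi-isomorphism. \qed

\subsection{Proof of Lemma~\ref{lem:zero}}\label{app:zero}
Let $v\in\fs^f$. The mode $w_{v,0}$ acts on $X(N)$ through its image in $U_0$, which commutes with $d_0$.
Let $\fz$ act by $\gamma$. We obtain an endomorphism of $H^0(X(N))=\bar H(N)$ for every $\fs$-module $N$, and it is
natural in $N$. Taking $N=U(\fs)$ shows that it is the action of an element $\zeta_v\in Z$.

Embed $Z$ in $\mathsf G$ by $\zeta\mapsto\zeta(1)$, and filter $\mathsf G$ by degree. This filtration is
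non-negative, and $\gr\mathsf G=\CC[-f+\fm^\perp]$, where $\fm^\perp\subset\fs$.
The image of $Z$ is killed by each $e_\beta+1$, so $\gr Z$ consists of $\fm$-invariant functions.
By \cite[Lemma 2.1]{GG}, the action map
\[
\exp(\fm)\times(-f+\fs^e)\to-f+\fm^\perp
\]
is an isomorphism. Hence restriction embeds $\gr Z$ in $\CC[-f+\fs^e]=\Sym(\fs^f)$.

To compute $\zeta_v(1)$, apply $w_{v,0}$ to $1\otimes1\in U(\fs)\otimes F_0$. Then use the relation
$u\otimes\Phi_{a,0}u'\equiv-au\otimes u'$, which holds in cohomology and respects degrees.
The terms of the symbol that contain odd variables kill $1\otimes1$.
So the symbol of $\zeta_v$ is $v$ plus products of at least two elements of $\fs_{\le1/2}$.
Such elements restrict to linear functions on $\fs^e$, of positive degree.
Thus the restricted symbol is $v$ plus a polynomial in generators of lower degree.
These symbols freely generate $\Sym(\fs^f)$, and the lemma follows. \qed

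\subsection{Proof of Theorem~\ref{thm:main}(b)}
The functor $H_f$ is exact on positive energy $\Vk$-modules which are sums of finite-dimensional
$\fg$-modules \cite[\S4]{A15}. Hence $H_f(\Vk/\cI)=\Wk/H_f(\cI)$.
The twisted fields of $\Vk$ on $M$ are obtained from the untwisted ones by Li's operator $\Delta(x,z)$ \cite{Li},
which is invertible and preserves ideals. So if $\cI$ kills $M$, then $H_f(\cI)$ kills $H(M)$.

For the converse, suppose that $H_f(\cI)$ kills $H(M)$ but $\cI$ does not kill $M$.
Let $\cJ\subset\cI$ be the graded ideal of elements acting by zero. Let $Y$ be the lowest graded piece of
$\cI/\cJ$, say of degree $p$. It is a finite-dimensional $\fg$-module killed by $t\fg[t]$.
The modes of its elements on $M$ satisfy $[a_m,y_n]=(ay)_{m+n}$.
Let $Y_j$ be the $j$-eigenspace of $x$. An element $y\in Y_j$ has conformal weight $p-j$, and we give its modes
this degree.

\emph{Step 1: cocycles.}
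Let $V(Y)$ be the $\hat\fg$-module induced from $Y$. Inside $V(Y)\otimes\mathcal F$, consider the subcomplex
$C^-Y$ generated from $Y$ by $C^-$. It has a basis of ordered monomials in the creation modes of the generators of
$C^-$, applied to a basis of $Y$. It is finite-dimensional in each conformal weight.
The non-empty monomials span a subcomplex $C^-_+Y$, because $d$ raises the ghost number.

Filter $C^-_+Y$ first by degree and then by the number of factors, as in Steps 2 and 4 above.
The resulting complex is $\Sym^{>0}(\mathfrak c)\otimes Y$, where $\mathfrak c$ is a sum of copies of
$\ad f\colon\fg_{\le1/2}\to\fg_{<0}$, placed in ghost numbers $0$ and $1$.
This map is surjective, so $H^1(C^-_+Y)=0$.
Hence each $y\in Y_j$ extends to a cocycle $c_y\in y+C^-_+Y$ of the same conformal weight.
We take $y$ and $c_y$ to be $\fz$-homogeneous.

By exactness of $H_f$, the class of $c_y$ in $H_f(\cI/\cJ)$ comes from $H_f(\cI)$.
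So the modes of $c_y$ act by zero on $H(M)$.

\emph{Step 2: two lowest layers.}
For a subspace $M_1\subset M$, let $YM_1$ be the span of the vectors $y_nu$ with $u\in M_1$.
It is a submodule if $M_1$ is. Let $n'$ be the least depth of $M'=YM\ne0$.
Let $n''$ be least such that $YM_{[n'']}$ is non-zero in depth $n'$.
Let $M''$ be the submodule generated by the layers of depth less than $n''$. Then
\[
YM''=U(\hat\fu_-)\,YM_{[<n'']}
\]
vanishes in depth $n'$. The $y_n$ map $A=M/M''$ to $A'=M'/YM''$.
These modules have least depths $n''$ and $n'$, and $A'_{[n']}=M'_{[n']}$.

Let $T_j\subset M'_{[n']}$ be spanned by those $y_nu$ of depth $n'$ with $y\in Y_{\ge j}$ and $u\in A_{[n'']}$.
Each $T_j$ is stable under $\fn_0$. Their union $T$ is a non-zero $\hat\fl$-submodule of $M$.

\emph{Step 3: conclusion.}
By Proposition~\ref{prop:exact}, $H(M)\to H(A)$ is surjective and $H(M')\to H(M)$ is injective.
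So the modes of $c_y$ induce the zero map $H(A)\to H(A')$.

Let $y\in Y_j$. As in Appendix~\ref{app:K}, $(c_y)_n$ is a series of monomials $u_-y'_mu_0u_+$ of degree at most
$p-j$. From depth $n''$ to depth $n'$, only the terms with $u_-=u_+=1$ act.
Apart from $y_n$ itself, each of these has $y'\in Y_{>j}$.
For the terms of top degree, this holds because they come from $C^-_+Y$ and the generators of $C^-$ have positive
weight. For the terms of lower degree, it follows from \eqref{eq:pos}.

Now apply $(c_y)_n$ to $u\otimes1\in X(A_{[n'']})$, where $y_nu$ has depth $n'$.
We find that the class of $y_nu$ in $\bar H(M'_{[n']})$ lies in the image of $T_{j+1/2}\otimes\cA$.
This is the image of $T_{j+1/2}$, since that space is stable under $\fn_0$.
By descending induction on $j$, the image of $T$ in $\bar H(M'_{[n']})$ is zero.
By Lemma~\ref{lem:top}(i), $\bar H$ is exact, so $\bar H(T)=0$ and $S^{-1}T=0$.
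But $T\neq0$, and $S$ acts injectively on $M$. This contradiction completes the proof. \qed

\end{document}
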